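\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\K{{\mathbb K}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\D{{\mathbf D}}
\def\e{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[The Nagata--Biran--Szemberg threshold]{The Nagata--Biran--Szemberg threshold\\ in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\P^N$ be a nondegenerate projective manifold of dimension $n\ge3$ and degree $V$, other than a linear space, a quadric or a scroll over a curve. We prove that if $N\ge 9n-6$, then the Seshadri constant of $X$ at $r$ very general points equals $(V/r)^{1/n}$ for every $r\ge V$. This is the threshold that Szemberg conjectured for surfaces. It is optimal when $X$ is covered by lines, and it can fail when $N=2n+1$. With no condition on $N$ we prove the same equality for $r\ge V(1+1/V)^n$. The proof degenerates $X$ until its Newton--Okounkov body is a union of $r$ equal simplices.
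\end{abstract}

\maketitle

\section{Introduction}

Nagata asked how singular a plane curve of given degree can be at $r$ very general points, and the question makes sense on any projective manifold. Let $X\subset\P^N$ be a smooth irreducible complex variety of dimension $n$, not contained in a hyperplane. Write $L$ for the hyperplane class and $V=L^n$ for the degree. The {\bf Seshadri constant} at very general points $x_1,\dots,x_r$ is
$$\e(L;r)=\inf_\Gamma\frac{L\cdot\Gamma}{\sum_i\mult_{x_i}\Gamma},$$
where $\Gamma$ runs over the curves through at least one $x_i$. It is the algebraic counterpart of the largest capacity of $r$ equal disjoint symplectic balls in $X$. It satisfies the volume bound $\e(L;r)\le (V/r)^{1/n}$, and is called {\bf maximal} when equality holds. If $X$ is covered by lines then $\e(L;r)\le1$, so in general maximality cannot begin before $r=V$. Our main result says when it does begin there.

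\begin{theorem}\label{main}
Suppose that $n\ge3$ and that $X$ is not a linear space, a quadric hypersurface or a scroll over a curve. Then
$$\e(L;r)=(V/r)^{1/n}$$
in each of the following cases:
\begin{enumerate}
\item $r\ge V$ and $N\ge 9n-6$;
\item $r\ge V(1+1/V)^n$.
\end{enumerate}
\end{theorem}

The variety $X$ is not assumed to be general in any family. The threshold in (2) is less than $3V$ when $V\ge n$, and less than $V+n+1$ when $V\ge n^2$. Examples in Section \ref{comments} show that (1) needs a lower bound on $N$ that is linear in $n$, and that for fixed $V$ the threshold in (2) has to grow exponentially with $n$.

The problem of locating the threshold comes from surfaces. Szemberg conjectured that $\e(H;r)$ is maximal for $r\ge\nu^2H^2$ whenever $H$ is ample and $|\nu H|$ contains a smooth curve of positive genus \cite[Remark 5.1.24]{La}. After OpenAI proved Nagata's conjecture \cite{O1} and eventual maximality on all surfaces \cite{O2}, Bruce \cite{Br} obtained Szemberg's threshold when $|\nu H|$ contains an integral curve whose only singularity is a node that is not a base point. In higher dimensions the following is known.

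\begin{theorem}[\cite{O3}; see also \cite{I2}]\label{qual}
For every ample line bundle $H$ on a smooth complex projective variety of dimension $n\ge3$ there is an integer $r_0$ such that $\e(H;r)$ is maximal for all $r\ge r_0$.
\end{theorem}

A threshold of the form $C^nH^n$ is recorded in \cite{Max}. Theorem \ref{main}, applied to a very ample multiple $L=\nu H$, gives Szemberg's value $\nu^nH^n$. To my knowledge, no general threshold comparable to the degree was previously known for $n\ge3$. We do not use Theorem \ref{qual}. Since $\e(L;r)$ does not increase with $r$, part (1) determines every Seshadri constant of many varieties.

\begin{corollary}\label{lines}
If $X$ is as in Theorem \ref{main}, is covered by lines, and $N\ge9n-6$, then $\e(L;r)=\min\{1,(V/r)^{1/n}\}$ for all $r\ge1$.
\end{corollary}

For example, let $X$ be the coadjoint orbit of a compact simple group through a regular dominant weight $\lambda$ with $\min_{\alpha>0}\langle\lambda,\alpha^\vee\rangle=1$. It is covered by lines, and Weyl's formula gives $N+1\ge2^n$. So the corollary applies as soon as there are $n\ge6$ positive roots, in particular to $Sp(m)$ with $m\ge3$.

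Our starting point is the method of Halacheva and Pabiniak \cite{HP}, who found the Gromov width of regular rational orbits of $Sp(m)$ by degenerating the orbit and locating a simplex in its Newton--Okounkov body. Closely related uses of this idea appear in \cite{I1,FLP,Ka}. Here the whole body must be filled by $r$ simplices. A flag of linear sections gives a simplex with edges $(1,\dots,1,V)$, and we change it by further degenerations into one with edges $(b,\dots,b,rb)$. Each of the $n-1$ edges to be shortened requires a free parameter, and these parameters come from degenerating curves of positive genus.

Passing to the normal cone of a curve and tuning a shear by degenerating the curve is the idea of \cite{O1}, explained in \cite{Te} and recast with semistable models in \cite{Br}. Changing the edges of a simplex one at a time is the strategy of \cite{O3}. There each change uses an auxiliary nodal cubic and shrinks an edge by a large factor. We avoid this loss in two ways. We shorten edges by a move that keeps the base curve, so that one curve serves all the edges. We also find the required curves among the limits of linear sections of $X$ itself, using its local projective geometry.

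{\bf Organization.} Section \ref{tools} sets up the degenerations and the moves on simplices. Section \ref{proof} constructs the curves and proves Theorem \ref{main}.

\section{Tools}\label{tools}

Throughout, $k$ is an algebraically closed field containing $\C$, $R=k[[t]]$ and $\K=k((t))$.

\subsection{Detecting maximality with divisors}
Let $W\ne0$ be a finite-dimensional space of rational functions on a geometrically integral variety, and pass to an algebraic closure of the ground field. Let $m_r(W)$ be the largest $m$ with the following property: for any $r$ distinct smooth points at which $W$ is regular, some nonzero element of $W$ vanishes to order at least $m$ at all of them. This is a closed condition on the points, so it suffices to test general ones. The number $m_r(W)$ is unchanged by field extension. We regard sections of $dL$ as functions by dividing by a power of a linear form.

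The next criterion rests on a standard differentiation argument, in the spirit of \cite{EKL}.

\begin{proposition}\label{criterion}
Put $\beta=(V/r)^{1/n}$. If $m_r(H^0(X,dL))\le\beta d$ for all $d\ge1$, then $\e(L;r)=\beta$.
\end{proposition}

\begin{proof}
Choose very general $x_1,\dots,x_r$, and let $H_m\subset H^0(X,dL)$ consist of the sections of order at least $m$ at every $x_i$. Then $H_m=0$ for $m>\beta d$. Suppose that an irreducible curve $\Gamma$ satisfies $L\cdot\Gamma<aM$, where $M=\sum\mult_{x_i}\Gamma$ and $a<\beta$. Fix $a'\in(a,\beta)$ and an integer $c\ge0$ such that $T_X(cL)$ is globally generated.

Let $m\ge a'd$, and let $0\neq s\in H_m$ have order $j$ at a general point of $\Gamma$. The derivatives of order $j$ of $s$ give a nonzero section of $(\Sym^j\Omega_X)(dL)$ on the normalization of $\Gamma$, with at least $(m-j)M$ zeros. Pairing it with a suitable section of $\Sym^j(T_X(cL))$ gives
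$$(d+cj)\,L\cdot\Gamma\ge(m-j)M.$$
Hence $j\ge\eta d$, where $\eta=(a'-a)/(1+ca)$.

The quotient $H_m/H_{m+1}$ embeds in the space of $r$-tuples of forms of degree $m$ on $\P^{n-1}$. For $m\ge a'd$, the form at a point $x_i\in\Gamma$ has order at least $\eta d$ at a fixed tangent direction of $\Gamma$, as one sees on the blow-up. This imposes at least $(\eta d)^{n-1}/(n-1)!$ conditions. Summing over $m\le\beta d$,
$$h^0(X,dL)\le\left(\frac{V}{n!}-\frac{(\beta-a')\eta^{n-1}}{(n-1)!}\right)d^n+O(d^{n-1}),$$
which contradicts Riemann--Roch.
\end{proof}

\subsection{Degenerating linear systems}
Let $\mathcal Y$ be a smooth $R$-scheme with geometrically integral fibers $Y_\K$ and $Y_k$. If $F\ne0$ is a rational function on $Y_\K$, of order $a$ along $Y_k$, its {\bf reduction} is $\overline F=(t^{-a}F)|_{Y_k}$. We need the usual semicontinuity in the following form.

\begin{lemma}\label{semi}
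Let $W\neq0$ and $W'$ be finite-dimensional spaces of rational functions on $Y_\K$ and $Y_k$. If $\overline F\in W'$ for all $0\ne F\in W$, then $m_r(W)\le m_r(W')$.
\end{lemma}

\begin{proof}
The elements of $W$ of nonnegative order along $Y_k$ form a free $R$-module of finite rank. Remove from $\mathcal Y$ the poles of a basis. By Hensel's lemma, $r$ general points of $Y_k$ lift to sections of $\mathcal Y$. Some $0\ne F\in W$ has order at least $m=m_r(W)$ at the resulting $\K$-points, and we may assume that $F$ has order zero along $Y_k$. Its Taylor coefficients along the sections lie in $R$, and those of degree less than $m$ vanish. The same is then true of $\overline F$.
\end{proof}

\begin{example}\label{zoom}
Let $(x_1,\dots,x_c)\colon Y\to\A^c$ be a smooth morphism of $k$-varieties, with irreducible fiber $Y_0$ over the origin. Given positive integer weights $\lambda_i$, the substitution $x_i=t^{\lambda_i}w_i$ defines a smooth $R$-scheme $Y\times_{\A^c}\A^c_R$ with fibers $Y_\K$ and $Y_0\times\A^c$. We call this {\bf zooming in} on $Y_0$. The reduction of a regular function on $Y$ is its initial form, the part of lowest weight in its expansion along $Y_0$.

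For a finite-dimensional space $W\subset\mathcal O(Y)$, let $\ini(W)$ be the span of the initial forms. A basis adapted to the weight filtration shows that $\dim\ini(W)=\dim W$, and that the reductions of elements of $W\otimes\K$ are exactly the nonzero elements of $\ini(W)$. Thus $m_r(W)\le m_r(\ini(W))$.
\end{example}

\subsection{Simplices over a curve}
For a $\Q$-divisor $D$ on a smooth projective curve $C$, write $D(p)$ for its coefficient at $p$, and $H^0(D)$ for the space of functions $F$ with $F=0$ or $\dv F+D\ge0$. The following notion is a variant of the divisorial polytopes of \cite{IS}.

\begin{definition}
A {\bf simplex over $C$} is a tuple $\D=(A;B_1,\dots,B_{n-1})$ of $\Q$-divisors of positive degree. It defines spaces of functions on $C\times\A^{n-1}$,
$$W_d(\D)=\bigoplus_{y\in\Z_{\ge0}^{n-1}}H^0\Big(dA-\sum_i y_iB_i\Big)\,w^y.$$
Its {\bf edges} are $(a_1,\dots,a_{n-1},h)$, where $h=\deg A$ and $a_i=h/\deg B_i$.
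\end{definition}

The Newton--Okounkov body of these spaces, for the orders in $w_1,\dots,w_{n-1}$ and at a general point of $C$, is the simplex spanned by the $a_ie_i$, $he_n$ and the origin. We write $\D\succeq\D'$ if $m_r(W_d(\D))\le m_r(W_d(\D'))$ for all $d$ and $r$. We define $X\succeq\D$ in the same way, with $H^0(X,dL)$ on the left.

\begin{proposition}\label{final}
If $\D$ has edges $(b,\dots,b,h)$ with $h\le rb$, then $m_r(W_d(\D))\le bd$.
\end{proposition}

\begin{proof}
Take $r$ points of $C\times\{0\}$ away from the divisors of $\D$. Suppose that $\sum F_yw^y$ has order at least $m$ at all of them, and that $F_y\ne0$. Then $F_y$ is a section of a divisor of degree $(h/b)(bd-|y|)\ge0$, with order at least $m-|y|$ at $r$ points. Hence $r(m-|y|)\le r(bd-|y|)$.
\end{proof}

The next move shortens one edge and lengthens the last. For monomials on $\P^1$ it is the compression used in \cite{O1,O3}. What matters here is that it works over any curve and keeps that curve.

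\begin{proposition}\label{move}
Let $\D$ be a simplex over $C$, let $p\in C$, and let $\delta\ge0$ be rational. Suppose that some $f\in H^0(B_1+\delta p)$ has $\ord_pf=-B_1(p)-\delta$. Put
$$\tau D=D+\frac{\deg D}{\deg B_1}\,\delta p,\qquad\theta=1+\frac{\delta}{\deg B_1}.$$
Then $\D\succeq(\tau A;\tau(B_1+\delta p),\tau B_2,\dots,\tau B_{n-1})$. The new simplex has edges $(a_1/\theta,a_2,\dots,a_{n-1},\theta h)$. The same holds with any $B_i$ in the role of $B_1$.
\end{proposition}

\begin{proof}
Zoom in on the hypersurface $w_1=f$. We may treat each monomial in $w_2,\dots,w_{n-1}$ separately. So let $D=dA-\sum_{i\ge2}y_iB_i$ and $0\neq F=\sum F_iw_1^i$ with $F_i\in H^0(D-iB_1)$. Write $F=(w_1-f)^jG$ with $G(f)\ne0$, and put $D'=D-j(B_1+\delta p)$. Since $\tau$ is linear, we have to show that $G(f)\in H^0(\tau D')$.

For $x\in C$, Gauss's lemma says that
$$\nu_x\Big(\sum F_iw_1^i\Big)=\min_i\big(\ord_xF_i-iB_1(x)\big)$$
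is a valuation. The hypothesis on $F$ means that $\nu_x(F)\ge-D(x)$ for all $x$. The hypothesis on $f$ gives $\nu_x(w_1-f)=-(B_1+\delta p)(x)$. Therefore $\nu_x(G)\ge-D'(x)$, that is, the coefficients of $G$ satisfy $G_i\in H^0(D'-iB_1)$. If $G_i\ne0$ then $i\le\deg D'/\deg B_1$, and so
$$G_if^i\in H^0(D'+i\delta p)\subset H^0(\tau D').$$
The edges are computed from $\deg\tau D=\theta\deg D$.
\end{proof}

The move requires $B_1(p)+\delta$ to be an integer. Over $\P^1$, with effective divisors, nothing else is required.

\begin{corollary}\label{shorten}
Let $\D$ be a simplex of effective divisors over $\P^1$ with edges $(a_1,\dots,a_{n-1},h)$. Let $0<b\le\min a_i$ be rational, and let $q_1,\dots,q_{n-1}\in\A^1$, repetitions being allowed. There are rational numbers $\gamma_i$, depending only on the edges, on $b$ and on the points $q_j$, with the following property. If $B_i(q_i)+\gamma_i\in\Z$ for all $i$, then $\D\succeq\D'$ for a simplex $\D'$ with edges
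$$(b,\dots,b,\;a_1\cdots a_{n-1}h/b^{n-1}).$$
\end{corollary}

\begin{proof}
For $i=1,\dots,n-1$ in turn, apply Proposition \ref{move} to $B_i$ at $q_i$, with $\delta=\delta_i$ chosen so that $\theta=a_i/b$. Each step adds to the divisors nonnegative multiples of $q_i$ that depend only on degrees. So at step $i$ the coefficient of $q_i$ in the current $B_i+\delta_iq_i$ is its original coefficient in $B_i$ plus a number $\gamma_i$ of the stated kind. If this coefficient is an integer $c$, we can take $f=(z-q_i)^{-c}$.
\end{proof}

\subsection{Obtaining fractional coefficients from a nodal curve}\label{nodal}
We now produce divisors with adjustable coefficients. This is the slope formula of tropical geometry, used for a single cycle in \cite{Br}. We prove the case that we need.

Let $k=\C$. For $q\ge2$ and positive integers $e_1,\dots,e_q$, consider the double cover $\mathcal C$ of $\P^1_R$ given by
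\begin{equation}\label{family}
v^2=\prod_{i=1}^q\big((z-i)^2-t^{2e_i}\big).
\end{equation}
Its geometric generic fiber $C$ has genus $q-1$. Its special fiber consists of two copies $C',C''$ of $\P^1$, meeting at the points $p_i$ where $z=i$. Near $p_i$ the family is $xy=t^{\ell_i}$ with $\ell_i=2e_i$. Here $x,y=(z-i)\pm v/u_i$, where $u_i$ is a square root of the product of the other factors, and the sign is chosen so that $y=0$ on $C'$. Put
$$\kappa=\sum_i\kappa_ip_i,\qquad\kappa_i=\frac{1/e_i}{\sum_j1/e_j}.$$
To a point $P\in C$ attach an effective $\Q$-divisor $\rho(P)$ of degree one on $C'$, according to its specialization $\overline P$:
$$\rho(P)=\begin{cases}\overline P&\text{if }\overline P\in C'\setminus C'',\\
(1-s)p_i+s\kappa&\text{if }\overline P=p_i\text{ and }\ord_tx(P)=s\ell_i,\\
\kappa&\text{if }\overline P\in C''\setminus C'.\end{cases}$$
Every rational $s\in(0,1)$ occurs at every node. Extend $\rho$ linearly.

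\begin{proposition}\label{reduce}
For every simplex $\D=(A;B_i)$ over $C$ we have $\D\succeq\rho\D:=(\rho A;\rho B_i)$, and the two have the same edges.
\end{proposition}

\begin{proof}
We claim that $\dv\overline F=\rho(\dv F)$ for every function $F\ne0$ on $C$, where $\overline F$ is its reduction to $C'$. Since $\rho$ preserves effectivity, it follows that $H^0(D)$ reduces into $H^0(\rho D)$, and Lemma \ref{semi} applies to $(\mathcal C\setminus C'')\times\A^{n-1}$.

Adjoining a root of $t$ does not change $\rho$, so assume that $F$ and its zeros and poles are defined over $\K$. Let $F$ have order $0$ along $C'$ and order $a$ along $C''$. The claim is clear away from the nodes. Let $P_j$ be the zeros and poles that specialize to $p_i$, with orders $m_j$ and with $\ord_tx(P_j)=s_j\ell_i$. In the completed local ring at $p_i$, which is normal,
$$\dv x=\ell_iC'',\qquad\dv(x-x(P_j))=P_j+s_j\ell_iC''.$$
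So $F^{\ell_i}$ is a unit times $x^{a-\ell_i\sum s_jm_j}\prod_j(x-x(P_j))^{\ell_im_j}$. Restricting to $C'$ gives
$$\ord_{p_i}\overline F=a/\ell_i+\sum_j(1-s_j)m_j.$$
Thus $\dv\overline F-\rho(\dv F)$ is a multiple of $\kappa$. It has degree zero, so it vanishes.
\end{proof}

\section{Proof of the main result}\label{proof}

From now on $X$ is as in Theorem \ref{main}. The normal cone of a curve section of $X$ gives a simplex with edges $(1,\dots,1,V)$, but over a curve that we cannot control. We first replace that curve by the curves \eqref{family}, with no loss of degree.

\begin{definition}
A smooth irreducible curve $\Gamma$ over $k$, not necessarily projective, is {\bf admissible} if for every $d$ there are finite-dimensional spaces $W_y\subset\mathcal O(\Gamma)$, for $y\in\Z_{\ge0}^{n-1}$ with $|y|\le d$, such that:
\begin{itemize}
\item every nonzero element of $W_y$ has at most $V(d-|y|)$ zeros, counted with multiplicity;
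\item $m_r(H^0(X,dL))\le m_r(\bigoplus W_yw^y)$ for all $r$.
\end{itemize}
\end{definition}

\begin{lemma}\label{adm}
\begin{enumerate}
\item If $C$ is smooth and projective and $C\setminus\{o\}$ is admissible, then $X\succeq(Vo;Vo,\dots,Vo)$.
\item Let $\mathcal U$ be a smooth curve over $R$ with geometrically integral fibers. If its geometric generic fiber is admissible, so is its special fiber.
\item Let $s_0,\dots,s_{n-1}$ be linear forms over $k$. Any irreducible open subscheme $\Gamma$ of $\{s_0\ne0,\ s_1=\dots=s_{n-1}=0\}\subset X_k$ that is smooth of dimension one is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a regular function on $C\setminus\{o\}$, the order of the pole at $o$ is the number of zeros.

(2) Fix $d$. After adjoining a root of $t$, the spaces $W_y$ are defined over $\K$. Take their reductions and apply Lemma \ref{semi}. If $F\in W_y$ has order zero along the special fiber, it is regular on $\mathcal U$, and its zero scheme is flat and quasi-finite over the complete ring $R$. Hence $\overline F$ has no more zeros than $F$.

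(3) Suppose first that $s_1,\dots,s_{n-1}$ cut out a smooth irreducible curve $C\subset X_k$. Zoom in on $\Gamma$ using the functions $s_i/s_0$ with equal weights. The conormal bundle of $C$ is $\mathcal O_C(-L)^{n-1}$, so the initial form of a section of $dL$ of order $j$ along $C$ lies in $\bigoplus_{|y|=j}H^0(C,(d-j)L)w^y$. As $L\cdot C=V$, this proves the claim.

In general, choose $s'_1,\dots,s'_{n-1}$ that cut out a smooth irreducible curve. Then so do the forms $s_i+ts_i'$ over $\overline\K$. The family that they define over $R$ is smooth along $\Gamma$, and (2) applies to a neighborhood of $\Gamma$ in it.
\end{proof}

Call a finite-dimensional space $U$ of regular functions on a smooth complex surface {\bf admissible} if, for every $k$ and every $u\in U\otimes k$, each smooth irreducible curve that is open in the scheme $\{u=0\}$ is admissible. This property survives shrinking the surface and multiplying $U$ by a unit. By Lemma \ref{adm}(3), the affine linear functions form an admissible space on any smooth affine piece of a surface cut out of $X$ by $n-2$ hyperplanes.

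\begin{lemma}\label{zoomadm}
If $U$ is admissible, so is any space $\ini(U)$ obtained from it by zooming in.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a smooth irreducible curve that is open in $\{u'=0\}$, where $u'\in\ini(U)\otimes k$. Lift $u'$ to an element $u\in U\otimes\K$ that is regular on the family of Example \ref{zoom}. Then $\{u=0\}$ is smooth over $R$ along $\Gamma$. Choose a connected smooth open part $\mathcal U$ of it with special fiber $\Gamma$. It has a section, so its generic fiber is geometrically integral, and Lemma \ref{adm}(2) applies.
\end{proof}

Let $T$ be a general three-dimensional linear section of $X$. Our hypotheses on $X$ enter through two classical results.

First, for $n\ge3$ the class $K_X+(n-1)L$ is nef unless $X$ is a linear space, a quadric or a scroll over a curve \cite[(11.2), (11.7)]{Fu}. By adjunction,
\begin{equation}\label{nef}
K_T\cdot\ell\ge-2\quad\text{for every line }\ell\subset T.
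\end{equation}
Second, if the Hessian of a general tangent hyperplane at a general point of a smooth nonlinear threefold has corank $c>0$, then the threefold contains a line of canonical degree $-(c+5)/2$ \cite[Theorem 2.4]{Ein}. (The corank is the dual defect.) By \eqref{nef}, this Hessian is therefore nondegenerate on $T$.

\begin{proposition}\label{elliptic}
For every elliptic curve $C$ over $k$ and every $o\in C$, the curve $C\setminus\{o\}$ is admissible.
\end{proposition}

\begin{proof}
A general projection maps $T$ finitely and birationally onto a hypersurface $T'\subset\P^4$. Near a general point, $T'$ is a graph $x_4=\varphi(x_1,x_2,x_3)$ with nondegenerate Hessian. We claim that at some point of this neighborhood there is a vector $e$ with $\partial_e^2\varphi=0$ and $\partial_e^3\varphi\ne0$. The argument is the classical one that characterizes quadrics by their cubic form.

If the claim fails, the cubic Taylor term is everywhere divisible by the quadratic one. Thus $\partial_e^3\varphi=\lambda(e)\,\partial_e^2\varphi$ for all constant vectors $e$, with $\lambda$ a holomorphic one-form. Along a straight line with direction $e$, this is a linear differential equation for $\partial_e^2\varphi$. So $\partial_e^2\varphi$ vanishes along the line if it vanishes at one point. It follows that $T'$, and hence $T$, contains a one-parameter family of lines through each point of an open set. But lines through a very general point are free, and move with that point fixed in a family of dimension $-K_T\cdot\ell-2$ \cite[II.3]{Ko}. This contradicts \eqref{nef}.

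Center the coordinates at a point given by the claim. After an affine change, $\varphi=x_2^2+x_1x_3+O(|x|^3)$, and the coefficient of $x_1^3$ is $-1$. On the surface $x_3=0$, zoom in on the origin with weights $2$ and $3$ for $z=x_1$ and $v=x_2$. The initial forms of $1,x_1,x_4$ are $1,z,v^2-z^3$. By Lemma \ref{zoomadm}, every smooth curve $v^2=z^3+az+b$ is admissible.
\end{proof}

For higher genus we use two elementary facts. The first is the prolongation property of fundamental forms \cite{GH}.

\begin{lemma}\label{derivative}
Let $U$ be a finite-dimensional space of regular functions on a smooth complex variety. At a general point, the graded space of polynomials $\ini(U)$, taken with equal weights, is closed under partial derivatives.
\end{lemma}

\begin{proof}
Over a dense open set, the elements of $U$ of order at least $j$ at $p$ form a vector bundle. A local section has the form $F_p(x)=\phi_p(x-p)+O(|x-p|^{j+1})$, with $\phi_p$ homogeneous of degree $j$. Then $\partial F_p/\partial p_i$ belongs to $U$ and equals $-(\partial_i\phi_p)(x-p)+O(|x-p|^j)$.
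\end{proof}

\begin{lemma}\label{staircase}
Let $\Sigma\subset\Z_{\ge0}^2$ be a finite set that is closed under decreasing coordinates and contains $(2,0)$ and $(0,2)$. There is a primitive vector $e$ such that $\Sigma$ contains a three-term progression with difference $e$, and at least $|\Sigma|/4$ lines parallel to $e$ meet $\Sigma$.
\end{lemma}

\begin{proof}
Let $c_0\ge c_1\ge\cdots$ be the numbers of points in the columns of $\Sigma$. If $c_1=1$, then $\Sigma$ is the union of a row and a column, and we take $e$ along the shorter one.

Otherwise put $j=\min\{\lfloor(c_0-1)/2\rfloor,c_1-1\}\ge1$ and $e=(1,-j)$. The points $(0,2j)$, $(1,j)$, $(2,0)$ lie in $\Sigma$. The points with second coordinate less than $j$ lie on distinct lines parallel to $e$, and so do the points of the first column. Hence the number of lines is at least
$$\max\Big\{c_0,\ \sum_i\min(c_i,j)\Big\}.$$
If $j=\lfloor(c_0-1)/2\rfloor$, then $c_i\le4j$ for all $i$, and the sum is at least $|\Sigma|/4$. If $j=c_1-1$, then $c_i\le2j$ for $i\ge1$, and we get at least $\max\{c_0,(|\Sigma|-c_0)/2\}\ge|\Sigma|/3$ lines.
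\end{proof}

\begin{proposition}\label{hyperelliptic}
If $N\ge9n-6$, then every affine curve $v^2=g(z)$ over $k$, with $g$ squarefree of degree $2n-1$, is admissible.
\end{proposition}

\begin{proof}
Let $S$ be a general hyperplane section of $T$, and let $p$ be a general point of $S$. Then $p$ is general in $T$, and $T_pS$ is a general plane in $T_pT$. The affine linear functions near $p$ form spaces $U_T$ on $T$ and $U$ on $S$, with
$$\dim U_T-1=\dim U=N-n+3\ge8n-3.$$

\emph{Step 1: the quadratic terms.} Zoom in on $p$ with equal weights. The quadratic part of $\ini(U_T)$ contains a form $Q$ of rank three. Suppose that $Q$ spans it. A cubic form whose partial derivatives are all proportional is a cube, and its derivatives have rank at most one. So Lemma \ref{derivative} leaves no forms of degree three or more, and $\dim U_T\le5$, which is false.

The quadratic part therefore contains a pencil of conics with an irreducible member. The general line $\P(T_pS)$ misses its finitely many base points. Thus $U_1=\ini(U)$ contains a pencil of binary quadrics without base points. In suitable linear coordinates, $z^2,v^2\in U_1$.

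\emph{Step 2: monomials.} Zoom in on the origin again, with weights $1$ and $2$. Homogeneous polynomials have monomials as initial forms, and $U_1$ is graded, so $U_2=\ini(U_1)$ is spanned by monomials. Their set of exponents $\Sigma$ contains $(2,0)$ and $(0,2)$. It is closed under decreasing coordinates, because $U_1$ is closed under derivatives. Since $|\Sigma|\ge8n-3$, Lemma \ref{staircase} gives a vector $e$ with at least $2n$ parallel lines meeting $\Sigma$.

\emph{Step 3: hyperelliptic equations.} Restrict to $(\C^*)^2$, and choose monomial coordinates $\xi,\eta$ such that $\xi$ has exponent $e$. After multiplication by a monomial, $U_2$ contains $1,\xi,\xi^2$, and also monomials $\xi^{i_a}\eta^a$ for $2n$ distinct integers $a$. Zoom in on $\xi=1$, with new coordinate $v$ coming from $\xi-1$. The result contains $v^2$ and these $2n$ powers $\eta^a$. By Vandermonde's determinant, their span contains elements of each order $0,\dots,2n-1$ at $\eta=1$. Zoom in on $\eta=1$, with new coordinate $z$ coming from $\eta-1$. We obtain a space of polynomials on $\A^2$ that contains
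$$v^2,\ 1,\ z,\ \dots,\ z^{2n-1}.$$
It is admissible by Lemma \ref{zoomadm}.
\end{proof}

Before the general argument, we show in a small case how an elliptic curve is used.

\begin{example}
Let $X$ be a cubic threefold. Proposition \ref{elliptic} and Lemma \ref{adm}(1) give the simplex $(3o;3o,3o)$, with edges $(1,1,3)$. Moves with $\delta=1$ at points $P_1$ and $P_2$ turn it into
$$A=3o+P_1+P_2,\quad B_1=3o+\tfrac73P_1+\tfrac43P_2,\quad B_2=3o+P_1+\tfrac94P_2,$$
with edges $(\frac34,\frac45,5)$. To shorten the second edge to $\frac34$ we need $\delta=\frac5{12}$, and no coefficient of $B_2$ permits this. Now apply $\rho$, with $o,P_1,P_2$ placed so that their images have coefficients $\frac13,\frac13,\frac19$ at $p_1$. Then $\rho B_2(p_1)+\frac5{12}=2$, and the move gives the edges $(\frac34,\frac34,\frac{16}3)$.
\end{example}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\beta=(V/r)^{1/n}$. Let $b_0=1$ in case (1) and $b_0=V/(V+1)$ in case (2), so that $\beta\le b_0$. Fix a rational $b\in[\beta,b_0]$. We will show that $X\succeq\D'$ for a simplex $\D'$ with edges $(b,\dots,b,V/b^{n-1})$. Since $V/b^{n-1}\le rb$, Proposition \ref{final} then gives $m_r(H^0(X,dL))\le bd$ for all $d$. Letting $b$ tend to $\beta$, the theorem follows from Proposition \ref{criterion}.

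\emph{Case (1).} Let $\gamma_i$ be the numbers of Corollary \ref{shorten} for the edges $(1,\dots,1,V)$ and the points $q_i=p_i$. For $i<n$ choose $c_i\in(0,1]$ with $c_i+\gamma_i\in\Z$, and put
$$\kappa_i=2c_i/V\quad(i<n),\qquad\kappa_n=1-\sum_{i<n}\kappa_i.$$
We have $\kappa_n>0$, because $V\ge N-n+1>2(n-1)$. Take the curve $C$ of \eqref{family} with $q=n$ and with $e_i$ proportional to $1/\kappa_i$. Let $o$ be its Weierstrass point $z=n+t^{e_n}$, $v=0$.

The curve $C\setminus\{o\}$ has the form treated in Proposition \ref{hyperelliptic}, so $X\succeq\D=(Vo;Vo,\dots,Vo)$ by Lemma \ref{adm}(1). At $o$ we have $x=y=t^{e_n}$, so $\rho(o)=\frac12(p_n+\kappa)$. Each divisor of $\rho\D$ therefore has coefficient $V\kappa_i/2=c_i$ at $p_i$ for $i<n$. Proposition \ref{reduce} and Corollary \ref{shorten} give $\D\succeq\rho\D\succeq\D'$.

\emph{Case (2).} Take the elliptic curve $C$ of \eqref{family} with $q=2$ and $e_1=e_2=1$. As $P$ varies, the coefficient of $p_1$ in $\rho(P)$ takes every rational value in $(0,1)$. Let $o,P_1,\dots,P_{n-1}$ be points with coefficients $s_0,s_1,\dots,s_{n-1}$, to be chosen below. By Proposition \ref{elliptic} and Lemma \ref{adm}(1), $X\succeq(Vo;Vo,\dots,Vo)$.

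For $i=1,\dots,n-1$ in turn, apply Proposition \ref{move} to $B_i$ at $P_i$ with $\delta=1$. Before step $i$, the divisor $B_i=Vo+P_1+\dots+P_{i-1}$ is integral and of positive degree, so Riemann--Roch provides $f$. With $\theta_i=(V+i)/(V+i-1)$, we obtain $X\succeq\D$, where $\D$ has edges $(1/\theta_1,\dots,1/\theta_{n-1},V+n-1)$ and
$$B_i=Vo+\sum_{j<i}P_j+(1+\theta_i)P_i+\theta_i\sum_{j>i}P_j.$$
These edges have product $V$ and do not depend on the points, and $1/\theta_i\ge b_0\ge b$. Let $\gamma_i$ be the numbers of Corollary \ref{shorten} for these edges and for $q_1=\dots=q_{n-1}=p_1$. Put $\sigma_i=s_i+\dots+s_{n-1}$ and $\sigma_n=0$. Then
$$\rho B_i(p_1)=(Vs_0+\sigma_1)+\theta_is_i+(\theta_i-1)\sigma_{i+1}.$$
Since $\theta_i>1$, we can choose rational $s_{n-1},\dots,s_1\in(0,1)$, in this order, such that
$$\theta_is_i+(\theta_i-1)\sigma_{i+1}+\gamma_i\in\Z.$$
Since $V>1$, we can then choose $s_0$ with $Vs_0+\sigma_1\in\Z$. Proposition \ref{reduce} and Corollary \ref{shorten} again give $\D\succeq\rho\D\succeq\D'$.
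\end{proof}

\subsection{Further comments}\label{comments}
By Kleiman's theorem, a $j$-dimensional subvariety $Z$ through $m$ of the points satisfies $L^j\cdot Z\ge m\,\e(L;r)^j$. Any $N$ points lie on a hyperplane, so $\e(L;r)$ is not maximal when $V<r\le N$. The Segre embedding of the product of $\P^1$ and a smooth quadric of dimension $n-1$ has $V=2n$ and $N=2n+1$. Thus the bound $9n-6$ in Theorem \ref{main}(1) cannot be lowered to $2n+1$, although I do not expect the constant $9$ to be optimal. The same argument shows that (1) fails for rational normal scrolls.

On a cubic hypersurface, four general points lie on a cubic surface. Hence $\e(L;r)^2\le3/4$ for $r\ge4$, and maximality then forces $r\ge3(4/3)^{n/2}$. Theorem \ref{main}(2) gives maximality for $r\ge3(4/3)^n$.

Two cases are not settled here. One is the range $V<r<V(1+1/V)^n$ when $N<9n-6$, which contains at most $n$ integers if $V\ge n^2$. The other is that of the excluded varieties. For a scroll over a curve of positive genus, all smooth curve sections are isomorphic, so they do not provide the degenerations of Section \ref{nodal}.

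\end{document}
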